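# Zeros of p-adic forms and solvable points: beyond the doubly exponential bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every prime $p$, any $r$ forms of degree at most $d$ over $\mathbb Q_p$ in more than $(2r)^{\exp(C\log^2 d)}$ variables have a nontrivial common zero. The previous general bound, due to Wooley (1998), was $(rd^2)^{2^{d-1}}$. We obtain similar bounds over $\mathbb Q^{\rm ab}$ and over totally imaginary number fields. As a consequence, Wooley's theorems on solvable and $p$-adic points of projective varieties hold without smoothness, and in far smaller dimension when the degree is large.

## 1. Introduction

For a field $K$, let $V_K(r,d)$ be the supremum of those $n$ for which some $r$ forms over $K$ in $n$ variables, of positive degrees at most $d$, have only the trivial common zero. Put $v_d=\sup_pV_{\mathbb Q_p}(1,d)$.

Artin conjectured that $v_d=d^2$. This is false: by Arkhipov–Karatsuba [AK] and Lewis–Montgomery [LM], $v_d\ge\exp(d^{1-o(1)})$ for infinitely many $d$. Brauer [Br] proved that $v_d$ is finite. Improving on Leep–Schmidt [LS], Wooley [W1] showed that $r$ forms of degree $d$ over $\mathbb Q_p$ have a nontrivial zero when
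$$n>(rd^2)^{2^{d-1}}.$$
In particular $v_d\le d^{2^d}$. Heath-Brown's survey [HB1] calls this bound "disappointingly large", and to my knowledge its doubly exponential shape has not been improved. Better results are known in small degree [HB1, Di], and, by the Ax–Kochen theorem, for primes that are very large in terms of $r$ and $d$.

Wooley also obtained doubly exponential bounds over totally imaginary fields [W1, W2]. In [W2] he showed that a smooth, geometrically integral projective variety of degree $D$ over an algebraic extension of $\mathbb Q$ has a solvable point if its dimension is at least $2^{2^D}$. He remarked that his method seems unable to reach $2^{2^{cD}}$ for any $c<1$.

Below, $C$ denotes a sufficiently large absolute constant, $r\ge1$ and $d\ge2$.

**Theorem 1.** *For every prime $p$,*
$$V_{\mathbb Q_p}(r,d)\le(2r)^{\exp(C\log^2d)}.$$

Thus $\log\log v_d=O(\log^2d)$. The previous upper bound for this quantity was $(\log2+o(1))d$, and the known lower bound, for infinitely many $d$, is $(1-o(1))\log d$.

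**Theorem 2.** (a) *If $K$ is algebraic over $\mathbb Q$ and contains all roots of unity, then $V_K(r,d)\le(2r)^{\exp(C\log^2d)}$.*

(b) *If $K$ is a totally imaginary number field of degree $\nu$, then $V_K(r,d)\le(2r\nu)^{\exp(C\log^3d)}$.*

**Corollary 3.** *Let $X$ be a geometrically integral projective variety over $K$, possibly singular, of degree $D\ge2$ and dimension at least $\exp\exp(C\log^2D)$.*

1. *If $K=\mathbb Q_p$, then $X$ has a $K$-point.*
2. *If $K$ is algebraic over $\mathbb Q$, then $X$ has a point over a cyclotomic, hence solvable, extension of $K$.*
3. *If $K=\mathbb Q$, and $X$ is smooth and has a real point, then $X$ has a rational point.*

For smooth $X$, part 2 already follows, with a better bound, from the Hasse principle of Frei–Madritsch [FM]. The new case there is that of singular $X$. We do not reach a singly exponential bound $v_d\le\exp(d^{O(1)})$, and our bounds improve the old ones only for large $d$.

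**Method.** Classical $p$-adic minimization [BL] uses linear changes of variables to improve the reduction of a form. It fails when the reduction is, for example, the square of a quadric. We instead minimize over graded algebras in which forms of any degree may be divided by $p$, at a price depending on the degree. A scaling argument shows that a minimal algebra has few generators. Minimality also forces its defining equations to have large strength relative to those of lower degree. Since one factor of a product has at most half the degree, these equations can be solved in $\log_2d$ stages, each costing a power $d^{O(1)}$.

The notion of relative strength comes from Lampert–Ziegler [LZ]; see also [LSZ]. Other borrowed ideas are credited where they are used.

## 2. Conventions

Variables carry positive integer weights, and the original variables $x_1,\dots,x_n$ have weight $1$. The words *degree* and *form* refer to these weights. We write $[P]_j$ for the component of degree $j$ of a power series, and $c\circ X=(c^{\operatorname{wt}X_a}X_a)_a$.

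The *strength* of a form of positive degree $j$ is the least $s$ such that it is a sum of $s$ products of two forms of positive degree. It is infinite if there is no such expression. Graded substitutions do not increase strength. A form of strength $s$ lies in an ideal generated by $s$ forms of positive degree **at most $j/2$**.

The *polars* at a point $\xi$ of a form $E$ of degree $i$ are the forms $[E(\xi+X)]_k$ with $1\le k<i$.

Replacing $d$ by a larger integer at most $2d$, we assume $d=2^T\ge4$. In a *list* of forms, each member has an assigned degree in $[1,d]$, and zero forms are allowed. For a list $E$, the sublists $E_j$, $E_{<j}$, and so on, are selected by degree.

Put $I_0=\{1\}$ and $I_t=(2^{t-1},2^t]\cap\mathbb Z$. Given integers $\gamma\ge1$ and $Y_T\ge4dr$, to be chosen later, define for $1\le t\le T$
$$Z_t=Y_t^\gamma,\qquad Y_{t-1}=Z_t^d.$$
Thus $Y_0=Y_T^{(\gamma d)^T}$. Define *prices* by
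$$w_j=1\quad(j\in I_T),\qquad w_j=w_{j+1}/Z_t\quad(j\in I_{t-1}).$$
The price $|E|$ of a list is the sum of $w_{\deg g}$ over its members $g$. Put $\omega_t=\min_{j\in I_t}w_j$ and $\sigma_t=Y_t\omega_t$. For $1\le t\le T$ we have
$$w_i\le w_{i+1}/Z_t\le\omega_t/Z_t\quad(i\le2^{t-1}),\qquad Z_t\sigma_t\le\sigma_{t-1}.\tag{2.1}$$
The last inequality holds because $\sigma_{t-1}=Z_t^{d-\#I_{t-1}}\omega_t\ge Z_t^2\omega_t$.

A list of price at most $\sigma_t$ has at most $Y_t$ members of degree greater than $2^{t-1}$, and at most $Y_0$ members in all.

## 3. Minimal models

A *primitive combination* of $E_j$ is a form $\lambda\cdot E_j$ with $\lambda\not\equiv0\pmod p$. Call a list $E$ over $\mathbb Z_p$ *regular* if the following holds for every $j$, every primitive combination $g$ of $E_j$, every integer $\kappa\ge0$, and every list $u$ of forms of degrees less than $j$:
$$p^\kappa g\in(E_{<j},u,p^{\kappa+1})\quad\Longrightarrow\quad(\kappa+1)|u|\ge w_j.$$
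Over $\mathbb F_p$, regularity means that $g\in(E_{<j},u)$ implies $|u|\ge w_j$. The reduction of a regular list is regular. In a regular list, the forms $E_1$ are linearly independent modulo $p$.

**Proposition 3.1.** *Let $f_1,\dots,f_r\in\mathbb Z_p[x]$ be forms of degrees in $[1,d]$, and let $N\ge1$. There are additional variables $z$, of weights at most $d$, and a regular list $E$ in $\mathbb Z_p[x,z]$ with one member for each additional variable, such that $|E|\le2dr$ and every $\mathbb Z_p$-zero $(x,z)$ of $E$ satisfies $f_i(x)\equiv0\pmod{p^N}$ for all $i$.*

*Proof.* Consider graded $\mathbb Z_p$-algebras $R\subset\mathbb Q_p[x]$ generated by $x$ and finitely many forms of degrees in $[1,d]$. Let $R^{<j}$ be the subalgebra generated by $x$ and the forms in $R$ of degree less than $j$. The module $Q_j(R)=R_j/(R^{<j})_j$ is finite. Put
$$\operatorname{cost}(R)=\sum_{j=1}^dw_j\operatorname{length}Q_j(R).$$
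Suppose $R'=R[u/p^k]$, where $u$ is a list of forms in $R$. Then $Q_j(R')$ is generated by the image of $Q_j(R)$ and the new generators of degree $j$. Hence
$$\operatorname{cost}(R')\le\operatorname{cost}(R)+k|u|-\sum_jw_j\operatorname{length}\ker\big(Q_j(R)\to Q_j(R')\big).\tag{3.1}$$

The possible costs are discrete and nonnegative. Choose $R$ of least cost among the algebras containing every $f_i/p^N$. Write $Q_j(R)=\bigoplus_a\mathbb Z/p^{e_{j,a}}$ with $e_{j,a}\ge1$, and lift the generators to forms $\zeta_{j,a}\in R_j$. Then $R=\mathbb Z_p[x,\zeta]$, and
$$p^{e_{j,a}}\zeta_{j,a}=G_{j,a}(x,\zeta_{<j})$$
for integral weighted forms $G_{j,a}$ of degree $j$. Take variables $z_{j,a}$ of weight $j$, and put
$$E_{j,a}=G_{j,a}(x,z_{<j})-p^{e_{j,a}}z_{j,a}.$$
A zero of $E$ satisfies $z=\zeta(x)$. Each $f_i/p^N$ is an integral polynomial in $x$ and $\zeta$, which gives the congruences.

*The price.* Let $R''$ be generated by $x$ and all $p^{2j-1}\zeta_{j,a}$. If a monomial of $G_{j,a}$ has $z$-factors of weights $j_1,\dots,j_l$, then each $j_i<j$ and $\sum j_i\le j$. Therefore $\sum(2j_i-1)\le2j-2$. It follows that
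$$p^{e_{j,a}-1}\cdot p^{2j-1}\zeta_{j,a}=p^{2j-2}G_{j,a}(x,\zeta)\in(R'')^{<j}.$$
Thus $\operatorname{cost}(R'')\le\operatorname{cost}(R)-|E|$. Also $p^{2d}f_i/p^N\in R''$, so adjoining all the $f_i/p^N$ to $R''$ raises the cost by at most $2dr$. Minimality gives $|E|\le2dr$.

*Regularity.* Suppose $p^\kappa\lambda\cdot E_j\in(E_{<j},u,p^{\kappa+1})$ with $\lambda$ primitive. Set $z_{\ge j}=0$ and $z_{<j}=\zeta_{<j}$, and let $R'=R[u(x,\zeta)/p^{\kappa+1}]$. Then
$$\sum_a\lambda_ap^{e_{j,a}-1}\zeta_{j,a}=\lambda\cdot G_j(x,\zeta)/p\in(R')^{<j}.$$
This element is nonzero in $Q_j(R)$ and zero in $Q_j(R')$. By (3.1) and minimality, $(\kappa+1)|u|\ge w_j$. ∎

We use regularity through the following consequence.

**Lemma 3.2.** *Let $E$ be regular with $|E|\le\sigma_t$, where $t\ge1$, and put $h=2^{t-1}$. For an integral point $\xi$, let $\mathfrak a_\xi$ be the ideal generated by $E_{\le h}$ and its polars at $\xi$. Let $g$ be a primitive combination of $E_j$, with $j>h$. If*
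$$p^\kappa g\in\mathfrak a_\xi+(u_1,\dots,u_s,p^{\kappa+1})$$
*for forms $u_i$ of degrees in $[1,h]$, then $(\kappa+1)(dY_t+s)\ge Z_t$. The same holds over $\mathbb F_p$ with $\kappa=0$.*

*Proof.* By (2.1), the polars have price at most $dY_t\omega_t/Z_t$, and the $u_i$ have total price at most $s\omega_t/Z_t$. Since $w_j\ge\omega_t$, regularity gives the claim. ∎

## 4. Bias and strength modulo prime powers

Let $\chi$ be the standard additive character of $\mathbb Q_p$, with kernel $\mathbb Z_p$. The symbol $\mathbb E$ denotes a uniform average. We need an inverse theorem with explicit dependence on the degree and the modulus.

**Proposition 4.1.** *There is an absolute constant $C_1\ge1$ with the following property. Let $P$ be a weighted form of degree $j\ge1$ over $\mathbb Z_p$, and let $Q$ be a polynomial over $\mathbb Q_p$ of degree less than $j$. Let $k\ge1$ and $c\ge(2jk)^{C_1jk}$ be integers. If, on averaging over integral points,*
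$$|\mathbb E\,\chi(p^{-k}P+Q)|\ge p^{-c},$$
*then $j!P$ modulo $p^k$ has strength at most $c^5$.*

The proof adapts known ideas: subadditivity of analytic rank [Lo], differentiation along a subvariety [Sch, CM], and passage to an extension field [MZ, CY].

*Proof.* **Step 1: multilinear forms.** Let $\mathcal O$ be the ring of integers in a finite unramified extension of $\mathbb Q_p$, with residue field $\mathbb F_q$. For a multilinear form $\Theta(x_1,\dots,x_e)$ over $\mathcal O/p^k$, with $e\ge2$, put
$$\beta(\Theta)=\mathbb E\,\chi(p^{-k}\operatorname{Tr}\Theta)=\operatorname{Prob}\big(\Theta(x_1,\dots,x_{e-1},\cdot)=0\big).$$
A *product* is a form $UV$, where $U,V$ are multilinear in complementary nonempty sets of slots. It satisfies $\beta(UV)\ge\operatorname{Prob}(U=0)\ge q^{-k}$.

If we add to $\Theta$ terms that are multilinear in proper subsets of the slots, the resulting character average has absolute value at most $\beta(\Theta)$. To see this, average over one slot at a time, using the triangle inequality to discard the terms not involving that slot. Apply this to $x\mapsto\Theta(x)+\Theta'(x+y)$ and to $y\mapsto\Theta(x+Ly)$, where $L$ is a linear substitution in each slot. Averaging over the remaining variable gives
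$$\beta(\Theta+\Theta')\ge\beta(\Theta)\beta(\Theta'),\qquad\beta(\Theta\circ L)\ge\beta(\Theta).\tag{4.1}$$

**Step 2: large fields.** Put $q_0(c)=\big(e(4c+2)^{(2c+1)e+1}\big)^4$. We claim that if $k=1$, $c\ge1$ is an integer, $q\ge q_0(c)$ and $\beta(\Theta)\ge q^{-c}$, then $\Theta$ is a sum of at most $2^ec$ products.

Let $\mathcal L_0$ be the set of coefficients of $\Theta$ as a linear form in $x_e$. Let $\Omega_0$ be their $\mathbb F_q$-zero set. For $i\le(2c+1)e+1$ we construct increasing sets $\mathcal L_i$ of polynomials of degree at most $D_i=e(2c+1)^i\le q^{1/4}$. They will vanish on decreasing sets $\Omega_i$ of density at least $q^{-c}(4c+2)^{-i}\ge q^{-c-1/4}$.

A zero of $\mathcal L_i$ at which the Jacobian has rank greater than $2c$ lies on a component of codimension greater than $2c$. By Bézout's inequality and the usual degree bound for point counts [HB2, Lemmas 5 and 6], such zeros have density at most $(D_i/q)^{2c+1}\le\frac12q^{-c-1/4}$. Hence some rank $\rho_i\le2c$ occurs on a subset $\Omega_{i+1}\subset\Omega_i$ of relative density at least $1/(4c+2)$. Form $\mathcal L_{i+1}$ by adjoining all minors of size $\rho_i+1$ of the Jacobian of $\mathcal L_i$.

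The $\rho_i$ are nondecreasing, so $\rho_i=\dots=\rho_{i+e}=\rho$ for some $i$. Take $\xi\in\Omega_{i+e+1}$ and $\phi_1,\dots,\phi_\rho\in\mathcal L_i$ with independent gradients at $\xi$. Complete them to formal coordinates using some of the original coordinates.

The derivative of a polynomial in one of these remaining coordinates, with the $\phi_a$ held fixed, is a unit times a bordered Jacobian minor. This derivation therefore sends the ideal $(\mathcal L_l)$ of the completed local ring into $(\mathcal L_{l+1})$, for $i\le l\le i+e$. So all such derivatives of $\mathcal L_0$ of order at most $e$ vanish at $\xi$. Consequently
$$\Theta(\xi+y,x_e)\equiv\sum_{a=1}^\rho\phi_a(\xi+y)\,b_a(y,x_e)\pmod{(y)^e},$$
with $b_a$ linear in $x_e$. Take the part linear in each of $y_1,\dots,y_{e-1}$. Since $\phi_a(\xi)=0$, this writes $\Theta$ as a sum of at most $2^{e-1}\rho\le2^ec$ products.

**Step 3: prime powers.** Now let $k$ be arbitrary. Suppose that $\beta(\Theta)\ge q^{-c}$ and $q\ge q_0(c_*)$, where $c_*=c(1+k2^e)^k$. The reduction of $\Theta$ modulo $p$ also has bias at least $q^{-c}$. Lift its decomposition from Step 2 and subtract it. The remainder is $p\Theta'$, and by (4.1) the form $\Theta'$ modulo $p^{k-1}$ has bias at least $q^{-c(1+k2^e)}$. Iterating, we write $\Theta$ as a sum of at most $c_*$ products.

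**Step 4: descent.** Let $\Theta$ be defined over $\mathbb Z/p^k$, with $\beta(\Theta)\ge p^{-c}$ and $c\ge(2ek)^{C_1ek}$. Put $\ell=c^2$ and $\ell_0=\lceil\log_2(e\ell)\rceil$. Take unramified extensions $\mathcal O_0/\mathbb Z_p$ of degree $\ell_0$ and $\mathcal O=\mathcal O_0[\theta]$ of degree $\ell$ over $\mathcal O_0$. Thus $q=p^{\ell\ell_0}$.

Expanding in a basis, the trace of $\Theta\otimes\mathcal O_0$ is a sum of $\ell_0^e$ linear substitutions of $\Theta$. Next write vectors over $\mathcal O$ as polynomials in $\theta$ of degree less than $\ell$, and interpolate at $e\ell$ elements of $\mathcal O_0$ that are distinct modulo $p$. This expresses $\operatorname{Tr}_{\mathcal O/\mathcal O_0}(\Theta\otimes\mathcal O)$ as a sum of $e\ell$ linear substitutions of $\Theta\otimes\mathcal O_0$. By (4.1),
$$\beta(\Theta\otimes\mathcal O)\ge p^{-ce\ell\ell_0^e}\ge q^{-ce\ell_0^e}.$$
For $C_1$ large we have $ce\ell_0^e(1+k2^e)^k\le c^{3/2}$ and $q\ge2^{c^2}\ge q_0(c^{3/2})$. Step 3 gives a decomposition over $\mathcal O$ into at most $c^{3/2}$ products. Expand one factor of each product in a $\mathbb Z_p$-basis of $\mathcal O$, and apply a linear projection $\mathcal O\to\mathbb Z_p$ fixing $1$. This writes $\Theta$ as a sum of at most $\ell\ell_0c^{3/2}\le c^4$ products.

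**Step 5: weighted forms.** Write $P=\sum_\alpha P_\alpha$, where $P_\alpha$ has ordinary degree $\alpha_i$ in the variables of weight $i$. There are at most $2^j$ types $\alpha$. For each type, apply Weyl differencing $\alpha_i$ times in the variables of weight $i$, for every $i$. This kills $Q$ and all the other types. It leaves a multilinear form $\Theta_\alpha$ of bias at least $p^{-2^jc}$ modulo $p^k$, whose diagonal restriction is $(\prod\alpha_i!)P_\alpha$.

If $\Theta_\alpha$ has just one slot, it vanishes modulo $p^k$. Otherwise Step 4 applies. Since $\prod\alpha_i!$ divides $j!$, the strength of $j!P$ modulo $p^k$ is at most $2^j(2^jc)^4\le c^5$. ∎

## 5. Proof of Theorem 1 for large primes

In this section and the next, take
$$\gamma=100d^2,\qquad S=2(2d)^{3T},\qquad Y_T=rM.$$
Here $M$ is an integer exceeding a large absolute constant, the number $S(d(d+1))^S$, and the threshold $(2jk)^{C_1jk}$ for $j=d(d+1)$, $k=S$. We can take $\log M\le\exp(O(\log^2d))$, and then
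$$Y_0^2\le(2r)^{\exp(O(\log^2d))}.$$

Assume $n>Y_0^2$, and scale the given forms to be integral. It suffices to show that the list $E$ of Proposition 3.1 has a $\mathbb Z_p$-zero with $x\not\equiv0\pmod p$. Indeed, the $f_i$ then have a primitive common zero modulo every $p^N$, and compactness proves Theorem 1.

In the rest of this section $p>d(d+1)$, and we work over $\mathbb F_p$. A zero is *smooth* if the Jacobian has full row rank there. Implied constants are absolute.

**Points with values in graded algebras.** Let $E$ be regular, in variables $X_a$ of weights at most $d$, with zero scheme $W$. Let $A$ be a commutative graded $\mathbb F_p$-algebra with finite-dimensional pieces, generated in degree $1$. Write $W(A)$ for the set of solutions with $X_a\in A_{\operatorname{wt}X_a}$.

After choosing bases, $W(A)$ is the zero set of a list of price at most $|E|\max_{i\le d}\dim A_i$, where the coordinates of $X_a$ receive the weight of $X_a$. The number of variables minus the number of equations is
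$$\delta(A)=\sum_a\dim A_{\operatorname{wt}X_a}-\sum_{g\in E}\dim A_{\deg g}.$$
This new list is again regular. Indeed, $A_j$ is spanned by the powers $\alpha^j$ with $\alpha\in A_1$, because $p>d$. Given a primitive combination of the new equations of degree $j$, some graded substitution $X_a\mapsto X_a\alpha^{\operatorname{wt}X_a}$ therefore turns it into a primitive combination of $E_j$. The same substitution sends the new equations of lower degree into $(E_{<j})$.

We also record a criterion for smoothness. Let $\delta$ be the number of variables minus the number of equations in $E$. Suppose that $W$ has $(1+O(\varepsilon))p^\delta$ points over $\mathbb F_p$ and $(1+O(\varepsilon))p^{2\delta}$ points over the dual numbers. Then
$$\text{all but a proportion }O(\varepsilon)\text{ of }W(\mathbb F_p)\text{ is smooth}.\tag{5.1}$$
This is because each zero has at least $p^\delta$ tangent vectors, and each nonsmooth zero has at least $p^{\delta+1}$. The points over the dual numbers form a set $W(A)$ with $\dim A_i=2$ for $i\ge1$.

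**Proposition 5.1.** *Let $E$ be a regular list over $\mathbb F_p$, in variables of weights at most $d$, with degrees at most $2^t$ and price at most $\sigma_t$. Its number of zeros is $p^{\#\mathrm{variables}-\#E}(1+\theta)$, where $|\theta|\le p^{-Y_t}$.*

*Proof.* For $t=0$ the equations are independent linear forms. Let $t\ge1$, and put
$$h=2^{t-1},\quad Y=Y_t,\quad Z=Z_t,\quad\varepsilon=p^{-Y_{t-1}},\quad m=Y^9.$$
Let $W$ now be the zero scheme of $E_{\le h}$. By induction and (2.1),
$$\#W(A)=(1+O(\varepsilon))p^{\delta(A)}\quad\text{whenever }\max_{i\le d}\dim A_i\le Z.\tag{5.2}$$
In particular, (5.1) holds for $W$.

**Step 1: jets of polynomial maps equidistribute.** Let $A_i$ be the space of polynomials of degree at most $(d+1)i$ in $s=(s_1,\dots,s_m)$. Let $J=\mathbb F_p[s]/(s)^{d+1}$, and put $B_0=\mathbb F_p$ and $B_i=J$ for $i\ge1$. Reduction gives a surjection of graded algebras $A\to B$.

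Both algebras are generated in degree $1$, and so is $A\times_BA$. To check the last assertion, note that its piece of degree $i$ is spanned by diagonal pairs and by the pairs $(s^\beta,0)$ with $d+1\le|\beta|\le(d+1)i$. Each of the latter is a product of one pair $(s^{\beta'},0)$ with $|\beta'|=d+1$ and $i-1$ diagonal pairs of degree $1$.

The relevant dimensions are at most $2(m+1)^{d(d+1)}\le Z$, so (5.2) applies to all three algebras. Moreover $\delta(A\times_BA)=2\delta(A)-\delta(B)$. The sum of the squares of the fibre sizes of $W(A)\to W(B)$ is $\#W(A\times_BA)$.

By Cauchy–Schwarz, the jet of a uniformly random $\varphi\in W(A)$ is therefore within total variation distance $O(\sqrt\varepsilon)$ of uniform on $W(B)$. By (5.1) and (5.2), the latter distribution is within $O(\varepsilon)$ of the following one: choose a uniform smooth point $\xi\in W(\mathbb F_p)$, and then a uniform $J$-point of $W$ above $\xi$.

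**Step 2: strength on a random jet.** Fix $j\in I_t$, a primitive combination $g$ of $E_j$, and a smooth point $\xi$. We claim that a uniform $J$-point $\eta$ above $\xi$ satisfies
$$\operatorname{Prob}\big([g(\eta)]_j\text{ has strength}\le Y^7\big)\le2p^{-Y^8}.\tag{5.3}$$

By the formal implicit function theorem, a subset of the $X_a$ are free coordinates on $W$ at $\xi$. For these coordinates substitute $X_a=\xi_a+\sum_{i=1}^dy_{a,i}$, where $y_{a,i}$ has weight $i$. Let $P(y)$ be the component of degree $j$ of the resulting series for $g$. Then $[g(\eta)]_j=P(y(s))$, where the $y_{a,i}(s)$ are independent uniform forms of degree $i$.

Modulo the ideal $\mathfrak a_\xi$ of Lemma 3.2, the formal arc $\theta\mapsto\xi+\theta\circ X$ lies on $W$. The coefficient of $\theta^j$ in $g$ along this arc is $g(X)$. By uniqueness in the implicit function theorem, the specialization $y_{a,\operatorname{wt}X_a}=X_a$, with all other $y_{a,i}=0$, sends $P$ to a form congruent to $g$ modulo $\mathfrak a_\xi$. Since $j/2\le h$, Lemma 3.2 shows that $P$ has strength at least $Z-dY>Y^{45d}$.

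Let $n_i$ be the dimension of the space of forms of degree $i$ in $s$. For a nonzero linear functional $\mu$ on the forms of degree $j$, regard $\mu(P(y(s)))$ as a weighted form in the coefficients of the $y_{a,i}(s)$. For a suitable linear form $\alpha(s)$, the substitution $y_{a,i}(s)=y_{a,i}\alpha(s)^i$ turns it into a nonzero multiple of $P$. So its strength exceeds $Y^{45d}$. By Proposition 4.1, its character average has absolute value less than $p^{-Y^{9d}}\le p^{-n_j}$.

Thus $P(y(s))$ takes each value with probability at most $2p^{-n_j}$. The number of forms of degree $j$ and strength at most $Y^7$ is at most $(jp^{2n_{j-1}})^{Y^7}\le p^{3n_{j-1}Y^7}$. Since $n_j\ge mn_{j-1}/d\ge2Y^8n_{j-1}$, this proves (5.3).

**Step 3: strength on a random polynomial map.** Homogenize, identifying $A_i$ with the forms of degree $(d+1)i$ in $s_0,\dots,s_m$. The group $\mathrm{GL}_{m+1}(\mathbb F_p)$ permutes $W(A)$, and the jets above are taken at $(1,0,\dots,0)$.

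Suppose that $g(\varphi)=\sum_{l\le Y^6}u_lv_l$, with factors of positive degree. Their degrees sum to at most $d(d+1)Y^6\le Y^7$. Warning's second theorem [Wa] says that a nonempty zero set of polynomials over $\mathbb F_p$ whose degrees sum to $\Delta$ has density at least $p^{-\Delta}$. Hence at least a proportion $\frac12p^{-Y^7}$ of the nonzero vectors are common zeros of all the factors.

If a linear substitution moves such a vector to $(1,0,\dots,0)$, then the component of degree $j$ of the jet of $g(\varphi)$ has strength at most $dY^6\le Y^7$. Averaging over linear substitutions, and using Step 1 and (5.3), we obtain
$$\operatorname{Prob}\big(g(\varphi)\text{ has strength}\le Y^6\big)\le2p^{Y^7}\big(2p^{-Y^8}+O(\sqrt\varepsilon)\big)\le p^{-3Y}.\tag{5.4}$$

**Step 4: counting.** Let $G=\sum_{i\in I_t}\lambda_i\cdot E_i$ with $\lambda\ne0$. Let $j$ be the largest index with $\lambda_j\ne0$, and put $g=\lambda_j\cdot E_j$. Outside the event in (5.4), the leading form of $G(\varphi)$ is $g(\varphi)$. Its degree is less than $p$, and its strength exceeds $(3Y)^5$. Proposition 4.1 then gives $|\mathbb E_s\chi(G(\varphi(s))/p)|<p^{-3Y}$, where $s$ ranges over $\mathbb F_p^{m+1}$.

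For each $s\ne0$, the point $\varphi(s)$ is within $O(\sqrt\varepsilon)$ of uniform on $W(\mathbb F_p)$, by Step 1 and symmetry. Therefore
$$\big|\mathbb E_{\xi\in W(\mathbb F_p)}\chi(G(\xi)/p)\big|\le2p^{-3Y}+O(\sqrt\varepsilon+p^{-m})\le3p^{-3Y}.$$
There are at most $p^Y$ choices of $\lambda$. Orthogonality of characters and (5.2) give the required count, with relative error $O(p^{-2Y})\le p^{-Y}$. ∎

Apply Proposition 5.1 with $t=T$ to the reduction of the model in Proposition 3.1, and to the list defining its points over the dual numbers. Their prices are at most $4dr\le\sigma_T$. By (5.1), the model has at least $p^n/2$ smooth zeros modulo $p$. At most $p^{Y_0}$ of them have $x=0$. Hensel's lemma lifts a smooth zero with $x\ne0$. This proves Theorem 1 for $p>d(d+1)$.

## 6. Proof of Theorem 1 for small primes

Now let $p\le d(d+1)$. We use a standard variant of Chevalley's theorem; compare [Sc].

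**Lemma 6.1.** *Suppose that $K$ polynomials over $\mathbb Z_p$, of ordinary degree at most $S$, vanish at the origin modulo $p^s$, where $1\le s\le S$. Let $m>KSp^S$ be an integer.*

(a) *If there are $m$ variables, there is a nonzero common zero modulo $p^s$ in $\{0,1\}^m$.*

(b) *In any number of variables, the common zeros modulo $p^s$ have measure at least $2^{-m}$.*

*Proof.* By Lucas's theorem, $\binom{u-1}{p^s-1}$ is congruent modulo $p$ to the indicator of $p^s\mid u$. The product of these expressions over our polynomials has degree less than $m$. Its alternating sum over $\{0,1\}^m$ is therefore zero, so the origin is not the only zero. This proves (a).

For (b), choose $m$ independent uniform vectors. By (a), some nonempty subset sum is a common zero. Each such sum is uniformly distributed. ∎

Let $E$ be the model from Proposition 3.1. Define $a_0=0$, and recursively, with $a=a_{t-1}$,
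$$k=2d(a+1),\qquad\tau=(d+1)k,\qquad b=(d+1)\tau,\qquad a_t=a+b.$$
Then $a_t+1\le(2d)^{3t}$, so $S>2a_T$.

**Proposition 6.2.** *For $0\le t\le T$ there is an integral point $\xi=(x,z)$ with $x\not\equiv0\pmod p$ such that*

1. *$E_{\le2^t}(\xi)=0$;*
2. *the cokernel of the Jacobian $DE_{\le2^t}(\xi)$ is killed by $p^{a_t}$;*
3. *$E(\xi)\equiv0\pmod{p^{S-a_t}}$.*

The case $t=T$ completes the proof of Theorem 1.

*Proof.* Since $n>Y_0^2$, Lemma 6.1(a) gives a primitive $x$ with $E(x,0)\equiv0\pmod{p^S}$. The linear forms $E_1$ are independent modulo $p$, so a correction divisible by $p^S$ makes them vanish. This settles $t=0$.

Suppose that $\xi$ has been constructed for $t-1$. Put $h=2^{t-1}$ and $Y=Y_t$, and take $a,k,\tau,b$ as above.

**Step 1: parametrizing the equations already solved.** Choose an integral matrix $L$ with $DE_{\le h}(\xi)L=p^aI$. We can write
$$p^{-2a}E_{\le h}(\xi+p^{2a}\circ X+p^aL\eta)=e(X)+(I+H(X,\eta))\eta.$$
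Here $e(X)=p^{-2a}E_{\le h}(\xi+p^{2a}\circ X)$, and both $e$ and $H$ have integral coefficients and zero constant term. This expression has a unique formal zero $\eta(X)$ with $\eta(0)=0$. Its entries are integral and lie in the ideal generated by $e(X)$. Put
$$\psi(X)=\xi+p^{2a}\circ X+p^aL\eta(X),$$
so that $E_{\le h}(\psi)=0$.

The homogeneous components of $p^{2a}e(X)$ lie in $\mathfrak a_\xi$. Hence, for an integral form $g$, the following congruence holds modulo $\mathfrak a_\xi$:
$$p^{2a}[g(\psi)]_j\equiv\begin{cases}p^{2a(j+1)}g,&\deg g=j,\\0,&\deg g<j.\end{cases}\tag{6.1}$$
For integral $y$, the series $\psi(p^\tau\circ y)$ converges and is congruent to $\xi$ modulo $p^{a+1}$. Let $\Phi(y)$ be the vector of all $E_i(\psi(p^\tau\circ y))$ with $i\in I_t$.

**Step 2: the new Jacobian is rarely degenerate.** We claim that for each primitive vector $\lambda=(\lambda_i)_{i\in I_t}$,
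$$\operatorname{Prob}_y\big(\nabla(\lambda\cdot\Phi)(y)\equiv0\bmod p^b\big)<p^{-Y^3}.\tag{6.2}$$

Let $\nu_i$ be the least valuation of an entry of $\lambda_i$, with $\nu_i=\infty$ if $\lambda_i=0$. Choose $j$ minimizing $\nu_j-kj$, and put $\nu=\nu_j$. Some $\nu_i$ is zero, so $\nu\le kd$ and $\nu+k\le\tau$. Also $\nu_i\ge\nu+k$ for $i>j$. Put
$$P=\Big[\sum_{h<i\le j}\lambda_i\cdot E_i(\psi)\Big]_j.$$
Every component of $\Phi$ of degree $l$ is divisible by $p^{\tau l}$. It follows that
$$\lambda\cdot\Phi\equiv p^{\tau j}P+(\text{terms of degree}<j)\pmod{p^{\tau j+\nu+k}},$$
and $\tau j+\nu+k\le b$.

Suppose that (6.2) fails. Introduce variables $v_l$ with the same weights as the $y_l$. Then
$$\mathbb E_{y,v}\,\chi\big(p^{-\tau j-\nu-k}\,v\cdot\nabla(\lambda\cdot\Phi)(y)\big)\ge p^{-Y^3}.$$
By Proposition 4.1, the form $j!\,v\cdot\nabla P$ has strength at most $Y^{15}$ modulo $p^{\nu+k}$. Substitute $v_l=(\operatorname{wt}y_l)y_l$ and use Euler's identity. We find that $j\cdot j!P\in(u,p^{\nu+k})$, where $u$ is a list of at most $Y^{15}$ forms of degree at most $h$.

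The form $g=p^{-\nu}\lambda_j\cdot E_j$ is a primitive combination. By (6.1),
$$p^\kappa g\in\mathfrak a_\xi+(u,p^{2a+\nu+k}),\qquad\kappa=\operatorname{ord}_p(j\cdot j!)+2a(j+1)+\nu.$$
Since $\operatorname{ord}_p(j\cdot j!)\le2d-2$, we have $\kappa+1\le2a+\nu+k\le S\le Y$. Lemma 3.2 now gives $Y(dY+Y^{15})\ge Z_t=Y^{100d^2}$, which is false. This proves (6.2).

**Step 3: solving the new equations.** The vector $\Phi$ has at most $Y$ entries. Sum (6.2) over the primitive $\lambda$ modulo $p^b$. Outside a set of measure at most $p^{bY-Y^3}<2^{-Y^2}$, the cokernel of $D\Phi(y)$ is killed by $p^b$.

The vector $E_{>h}(\psi(p^\tau\circ y))$ also has at most $Y$ entries. Modulo $p^{S-a}$, they are polynomials of degree at most $S$ that vanish at $y=0$. Since $Y>Sp^S$, Lemma 6.1(b) shows that their common zeros modulo $p^{S-a}$ have measure at least $2^{-Y^2}$. Choose such a zero $y$ outside the exceptional set.

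As $S-a>2b$, Hensel's lemma gives $y'\equiv y\pmod{p^{S-a-b}}$ with $\Phi(y')=0$. The cokernel of $D\Phi(y')$ is still killed by $p^b$. The point $\xi'=\psi(p^\tau\circ y')$ has primitive $x$-part and satisfies conditions 1 and 3.

Finally, consider the image of $DE_{\le2^t}(\xi')$. By the chain rule, it contains every vector that is zero in the coordinates of degree at most $h$ and divisible by $p^b$ in the others. Since $\xi'\equiv\xi\pmod{p^{a+1}}$, its projection to the coordinates of degree at most $h$ contains all multiples of $p^a$. The cokernel is therefore killed by $p^{a+b}$, which is condition 2. ∎

## 7. Global fields

In this section all variables have weight $1$. A system is *nonsingular* if its Jacobian has full row rank at every nonzero geometric zero. We first reduce arbitrary systems to nonsingular ones.

**Proposition 7.1.** *Let $K$ have characteristic zero, let $e\ge3$ be an integer, and take $\gamma=2de$ in Section 2. Suppose that, for $1\le t\le T$, the $K$-zeros are Zariski dense in the zero set of every nonsingular system of at most $Y_t$ forms of degrees at most $d$ in $Y_t^e$ variables. Then $V_K(r,d)\le Y_0$.*

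*Proof.* For a list $G$ in $K[x]$, let $\mathcal I(G)$ be the set of forms of degrees in $[1,d]$ that vanish at all its $K$-zeros. Put $Z_{T+1}=1$. We prove the following by induction on $t$.

$(*_t)$ *If $G$ has degrees at most $2^t$ and $|G|\le\sigma_t$, then $\mathcal I(G)\subset(H)$ for some list $H$ with degrees at most $2^t$ and $|H|\le(1+d/Z_{t+1})|G|$.*

This suffices. If $r$ forms have only the trivial zero, then by $(*_T)$ all the $x_i$ lie in the ideal of a list of price at most $(d+1)r\le\sigma_T$. That list has at most $Y_0$ members, so $n\le Y_0$.

For $t=0$, take $H=G$. Let $t\ge1$. Replace $G$ by a list of least price among those of degrees at most $2^t$ whose ideal contains $G$. This can only enlarge $\mathcal I(G)$. Write $G=(E,F)$, where $E$ has degrees at most $h=2^{t-1}$ and $F$ has degrees in $I_t$. If $F$ is empty, use $(*_{t-1})$. Otherwise put
$$Y=Y_t,\qquad m=Y^e,\qquad\mu=(m+1)^d,\qquad Z=Z_t=m^{2d}\ge5Y\mu.$$

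Call a linear map $U:K^m\to K^n$ *admissible* if $E(Us)=0$ identically. For such $U$, let $E_U$ be the list of coefficients of $E(Us+y)$, as a polynomial in $s$, that have positive degree in $y$. This list contains $E(y)$. By (2.1), $|E_U|\le(1+\mu/Z)|E|\le\sigma_{t-1}$. Thus $(*_{t-1})$ gives a list $H_U$ with
$$\mathcal I(E_U)\subset(H_U),\qquad|H_U|\le(1+3\mu/Z)|E|.\tag{7.1}$$
If $y$ is a $K$-zero of $E_U$, then $E$ vanishes on the span of $y$ and the image of $U$.

**Step 1: the systems $F(Us)$ are Zariski dense among all systems of their degrees.** We differentiate an equation of least degree, as in [BDE]. Suppose that a nonzero polynomial $P$ vanishes on the coefficients of $F(Us)$ for all admissible $U$, and choose $P$ of least degree. Then $dP\ne0$ at $F(Us)$ for some admissible $U$.

Write this differential as a family of linear functionals $\lambda_f$, indexed by $f\in F$. Let $j$ be the largest degree of an $f$ with $\lambda_f\ne0$. Choose a linear form $\alpha(s)$ such that the coefficients in
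$$g=\sum_{f\in F_j}\lambda_f(\alpha^j)f$$
are not all zero.

For each $K$-zero $y$ of $E_U$ and each $\theta\in K$, the map $s\mapsto Us+\theta\alpha(s)y$ is admissible. Substitute the corresponding restriction of $F$ into $P$, and take the coefficient of $\theta^j$. This is a form in $y$ belonging to $\mathcal I(E_U)$.

The linear term of the Taylor expansion of $P$ contributes $g(y)$. Every other contribution is a sum of products of at least two coefficients of $F(Us+y)$, whose positive degrees in $y$ sum to $j$. Hence $g\in(H_U,u)$, where $u$ lists those coefficients with degree in $[1,h]$. There are at most $Y\mu$ of them.

Now replace $E$ by $H_U$, adjoin $u$, and delete one member of $F$ that occurs in $g$. The new ideal still contains $G$. The price changes by at most
$$3\mu\sigma_t/Z+Y\mu\omega_t/Z-\omega_t=(4Y\mu/Z-1)\omega_t<0.$$
This contradicts minimality.

**Step 2: bounding $\mathcal I(G)$.** By Step 1, fix an admissible $U$ for which $F(Us)$ is nonsingular. By hypothesis, this system has a nonzero $K$-zero $s_0$. Put $\xi=Us_0$, and let $B$ be a right inverse of the Jacobian of $F(Us)$ at $s_0$. The formal implicit function theorem gives a vector $\eta(y)$ of power series, with entries in the ideal generated by $F(\xi+y)$, such that
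$$F(\xi+y+UB\eta(y))=0.$$
For $\Psi\in\mathcal I(G)$, put
$$\Psi^\sharp(y)=\big[\Psi(\xi+y+UB\eta(y))\big]_{\deg\Psi}.$$
Then $\Psi^\sharp\equiv\Psi$ modulo $F$ and its polars at $\xi$.

Let $y$ be a $K$-zero of $E_U$. Let $X_y\subset\mathbb P^m$ be defined by $F(Us+\theta y)=0$, in coordinates $(s:\theta)$. Its section $\theta=0$ is given by a nonsingular system, and therefore so is a general section $\theta=\alpha(s)$. Such sections, when defined over $K$, have dense $K$-points. So $\Psi(Us+\theta y)$ vanishes on them. Every component of $X_y$ has positive dimension, and hence $\Psi(Us+\theta y)$ vanishes on all of $X_y$.

In particular, it vanishes on the formal arc $(s_0+B\eta(\theta y),\theta)$. Thus $\Psi^\sharp(y)=0$, and (7.1) gives $\Psi^\sharp\in(H_U)$.

We may therefore take $H$ to consist of $H_U$, $F$, and the polars of $F$ at $\xi$. Since $w_{j-1}\le w_j/Z_{t+1}$ for $j\in I_t$,
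$$|H|\le(1+3\mu/Z)|E|+(1+d/Z_{t+1})|F|.$$
Finally $3\mu/Z\le1/Y\le1/Z_{t+1}$, which proves $(*_t)$. ∎

**Proof of Theorem 2.** We use the following result of Frei and Madritsch [FM, Theorem 1.1 and §1.2]. Over a number field, a nonsingular system of $R$ forms of degrees at most $d$ in more than $R^2d^22^{d-1}$ variables defines a projective variety satisfying the Hasse principle and weak approximation. This variety is smooth and geometrically integral. So if it has points everywhere locally, its rational points are Zariski dense.

(a) Take $Y_T=d^22^dr$ and $e=3$. A nonsingular system as in Proposition 7.1 is defined over a number field $K_0\subset K$, and has points in all but finitely many completions of $K_0$.

By Lang's theorem [La], forms over the maximal unramified extension of a $p$-adic field have a nontrivial common zero whenever the number of variables exceeds the sum of their degrees. Unramified extensions are generated by roots of unity. After adjoining finitely many roots of unity to $K_0$, including $\sqrt{-1}$, the system therefore has points everywhere locally. Proposition 7.1 applies, and gives
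$$V_K(r,d)\le(d^22^dr)^{(6d^2)^T}\le(2r)^{\exp(O(\log^2d))}.$$

(b) Let $e_0=\exp(O(\log^2d))$ be an integer exponent valid in Theorem 1. Restriction of scalars gives $V_{K_v}(R,d)\le(2R\nu)^{e_0}$ at each finite place $v$. There is no obstruction at the infinite places. Take $Y_T=d^22^dr\nu$ and $e=2e_0+3$. Proposition 7.1 again applies, and gives
$$V_K(r,d)\le Y_T^{(2d^2e)^T}\le(2r\nu)^{\exp(O(\log^3d))}.\qquad∎$$

**Proof of Corollary 3.** Let $k=\dim X$. The linear span of $X$ is defined over $K$ and has dimension $k+c$ with $c<D$ [Ha, Corollary 18.12]. Choose coordinates $(x_0,\dots,x_k,y_1,\dots,y_c)$ on it such that $X$ does not meet $\{x=0\}$. Projection to $\mathbb P^k$ is then finite and surjective of degree $D$. On $X$, each $y_i$ satisfies its characteristic equation
$$y_i^D+a_{i1}(x)y_i^{D-1}+\dots+a_{iD}(x)=0,$$
where $a_{ij}\in K[x]$ is a form of degree $j$.

Let $K'/K$ be an extension with $k+1>V_{K'}(D^2,D)$. The $a_{ij}$ have a nontrivial common zero $x$ over $K'$. The geometric fibre of $X$ over $x$ is nonempty, and all its points have $y=0$. Hence $(x:0)\in X(K')$.

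Theorem 1 now gives part 1. Theorem 2(a), with $K'$ obtained by adjoining all roots of unity to $K$, gives part 2. Part 3 follows from part 1 and the theorem of Browning and Heath-Brown [BHB, Theorem 1.1] that a smooth, geometrically integral projective variety over $\mathbb Q$ of degree $D$ and dimension at least $(D-1)2^D-1$ satisfies the Hasse principle. ∎
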